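\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\def\T{\mathbb T}\def\R{\mathbb R}\def\N{\mathbb N}
\def\TT{\mathcal T}\def\XX{\mathcal X}\def\YY{\mathcal Y}\def\GG{\mathcal G}
\def\PP{\mathcal P}\def\EE{\mathcal E}\def\II{\mathcal I}\def\UU{\mathcal U}
\def\KK{\mathcal K}\def\ZZ{\mathcal Z}\def\V{\mathfrak V}
\def\eps{\varepsilon}\def\dist{{\rm dist}}\def\osc{{\rm osc}}
\def\tPhi{\widetilde\Phi}\def\tom{\widetilde\omega}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Instance optimal adaptive BEM with anisotropic meshes\\ for weakly-singular integral equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

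\begin{abstract}
We construct an adaptive Galerkin boundary element method with anisotropic meshes in 3D and prove that it is instance optimal in the energy norm: up to constants, no admissible mesh of comparable size has a smaller error. Admissible meshes have arbitrary aspect ratios and include the usual hierarchical meshes and graded tensor meshes. The result covers every polynomial degree, systems like linear elasticity, and all data in $H^{1/2}$, without oscillation terms or a saturation assumption. It also bounds every intermediate linear system, and the work per step is polynomial in their size. A least-squares variant is instance optimal in $L^2$ among all dyadic anisotropic meshes, uniformly in the degree. For edge singularities, we obtain the full order $N^{-(2p+3)/4}$ and, with increasing degree, exponential convergence. The algorithm remeshes, and we show that no sequence of nested meshes can satisfy the same guarantee.
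\end{abstract}

\maketitle

\section{Introduction}

\subsection{State of the art}
On shape-regular meshes, adaptive boundary element methods (BEM) reduce the weighted-residual error estimator at the best possible algebraic rate \cite{fkmp,gantumur,axioms}. Gantner and Praetorius \cite{gp1,gp2} extended this result to elliptic systems and hierarchical splines; see also the survey \cite{review} and, for functional estimators, \cite{bfpp}. For finite elements, one even has instance optimality, with coarsening \cite{bdd}, without coarsening \cite{dks}, and for $hp$-refinement \cite{binev,cnsv}. Restrictions on the marking strategy have recently been removed in \cite{ds26,li}. All these results compare with shape-regular meshes only.

In 3D, this is a serious restriction, because solutions are generically singular along the edges of the geometry. For the cube, the algorithm of \cite[Section~4.1]{gp2} shows a rate of about $N^{-1/2}$ in the number $N$ of elements for each degree $p\in\{0,1,2\}$, whereas smooth solutions allow for $N^{-(2p+3)/4}$. Thin elements along the edges cure this. If they are placed {\sl a~priori}, one recovers optimal algebraic rates \cite{ps} or exponential convergence \cite{hms}. Adaptive anisotropic strategies perform well in experiments \cite{fp,arcme}, but their analysis stops at convergence of the estimator, without any rate \cite{afp}. Tensor-product wavelets offer a different route \cite{dauge,hvr}. They can yield higher rates per unknown than meshes do, but their benchmark is $N$-term approximation in one fixed basis. We are not aware of an optimality theorem for adaptively generated anisotropic \emph{meshes}, for either boundary or finite elements.

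There are two obstacles. First, the existing proofs use that the overlay of two meshes with $N$ elements has $\mathcal O(N)$ elements. The overlay of $N$ horizontal and $N$ vertical strips has $N^2$. Second, the energy norm is non-local, and its localization to element patches \cite{faermann} relies on shape-regularity.

\subsection{Outline}
Section~\ref{sec:prelim} states the model problem. Section~\ref{sec:bem} introduces the meshes, the algorithm, and the main result, Theorem~\ref{thm:main}: instance optimality in the energy norm among admissible anisotropic meshes. Theorem~\ref{thm:L2} is its counterpart in $L^2$, which needs no admissibility and is uniform in $p$. Section~\ref{sec:examples} derives the rates for edge singularities, including the cube problem of \cite{gp2}, and shows that refinement alone cannot suffice. Section~\ref{sec:proof} proves both theorems. Its two main ingredients address the two obstacles. The \emph{weak overlay estimate} (P2) replaces the overlay of meshes by a bound for the sum of their spaces. The estimates (P3)--(P4) compare the best-approximation error in $H^{-1/2}$ with an additive functional, uniformly in the aspect ratios and without logarithmic loss.

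Several tools are borrowed. The alternation of error reduction and coarsening is that of \cite{cdd,bdd,cnsv}. Our inner loop is an orthogonal greedy algorithm, cf.~\cite{bcdd}. Best anisotropic dyadic partitions of a \emph{known} function in $L^2$ were computed by Donoho \cite{donoho}, and the reduction of closure problems to minimum cuts is due to Picard \cite{picard}. We also use moment-preserving averaging as in nonconforming methods \cite{vz}, and the idea of unbalanced Haar bases \cite{gs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}
Let $p\in\N_0$, let $\PP_p$ be the univariate polynomials of degree at most $p$, and set $h_j:=2^{-j}$. Unless stated otherwise, the constants hidden in $\lesssim$ and $\simeq$ depend only on the boundary, its parametrization, the integral operator, and $p$. Two closed sets \emph{touch} if they intersect.

\subsection{Parametrization and Sobolev spaces}
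Let $\Gamma$ be the boundary of a bounded Lipschitz domain $\Omega\subset\R^3$. We suppose that $\Gamma$ is the union of finitely many patches $\Gamma_m=\gamma_m([0,1]^2)$ with bi-Lipschitz $\gamma_m$. Two patches are disjoint or share one corner or one side, and on a common side the parametrizations agree up to orientation.

We identify each patch with the unit square. Functions $v$ are pulled back to $v\circ\gamma_m$, and densities $\psi$ to $(\psi\circ\gamma_m)\det(D\gamma_m^\top D\gamma_m)^{1/2}$. Then, the duality pairing $\langle\cdot,\cdot\rangle$ extends the scalar product $(\cdot,\cdot)$ of $L^2$ on the parameter squares, whose norm is $\|\cdot\|$. We write $\|\cdot\|_s$ for the norm of $H^s=H^s(\Gamma)$. The space $H^1$ consists of the patchwise $H^1$-functions with matching traces. The space $H^{1/2}$ carries the Sobolev--Slobodeckij norm and is the interpolation space between $L^2$ and $H^1$, and $H^{-1/2}$ is its dual; see \cite{mclean}.

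\subsection{Model problem}
Given $0\ne f\in H^{1/2}$, we seek $\phi\in H^{-1/2}$ with
\begin{equation}\label{eq:model}
\V\phi=f,
\end{equation}
where $\V:H^{-1/2}\to H^{1/2}$ is linear and bounded, and $a(\psi,\chi):=\langle\V\psi,\chi\rangle$ is symmetric and elliptic. Examples are the single-layer operators of the Laplace and the Lam\'e equation. We use scalar notation; for systems, all constructions are applied to each component. The Galerkin approximation $\Phi$ in a finite-dimensional space $\YY\subset L^2$ is defined by $a(\Phi,\chi)=\langle f,\chi\rangle$ for all $\chi\in\YY$. It minimizes the error in the energy norm $\|\cdot\|_a\simeq\|\cdot\|_{-1/2}$. Moreover,
\begin{equation}\label{eq:residual}
\|f-\V\Psi\|_{1/2}\simeq\|\phi-\Psi\|_{-1/2}\quad\text{for all }\Psi\in H^{-1/2}.
\end{equation}

\section{Boundary element method with anisotropic meshes}\label{sec:bem}

\subsection{Anisotropic meshes}\label{sec:meshes}
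Let $\TT_0$ be the set of patches. The set $\T_{\rm all}$ of \emph{dyadic meshes} consists of all meshes obtained from $\TT_0$ by repeatedly bisecting an element in either direction. For $\TT\in\T_{\rm all}$, let $\XX(\TT)$ be the space of densities which lie in $\PP_p\otimes\PP_p$ on each element. Let $\GG_j$ be the uniform mesh of squares of side $h_j$, which we call squares of \emph{level} $j$.

A mesh is \emph{striped} if it arises in two stages. First, squares are repeatedly \emph{quartered}. The final squares of this stage are the \emph{cells}. Second, each cell is cut into strips by any number of bisections, all parallel to one direction which may depend on the cell. For a rectangle that is \emph{bisected} in the second stage, the two sides parallel to the cut are its \emph{lateral sides}, and their distance is its \emph{thickness}. The \emph{length} of an element is that of its longer side, i.e., the side of its cell. We consider two grading conditions:
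\begin{enumerate}
\item[\bf(G1)] The lengths of touching elements differ at most by the factor $2$.
\item[\bf(G2)] If two elements share a segment, then their extents normal to this segment differ at most by the factor $2$.
\end{enumerate}
Let $\T_{\rm gr}$ be the set of striped meshes with (G1). Let $\T\subset\T_{\rm gr}$ be the set of \emph{admissible} meshes, which also satisfy (G2). Note that (G1) is equivalent to the following implication for all $Q,Q'\in\GG_j$ with $j\ge1$:
\begin{equation}\label{eq:closure}
Q\text{ is quartered and touches }Q'\quad\Longrightarrow\quad\text{the parent of }Q'\text{ is quartered}.
\end{equation}
For $\TT\in\T_{\rm gr}$, let $\TT^\sharp\in\T_{\rm gr}$ arise by cutting each element into $4\times4$ congruent parts.

\begin{remark}\label{rem:class}
{\rm(a)} A mesh of squares is admissible if the levels of touching elements differ at most by one. This covers the admissible hierarchical meshes of \cite{gp2} over $\TT_0$.

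{\rm(b)} Every tensor product of dyadic partitions of $[0,1]$ is striped: quarter a square $I\times J$ if and only if both $I$ and $J$ are subdivided. Call a dyadic partition $\KK$ {\rm regular} if it is symmetric about $1/2$ and adjacent lengths differ at most by the factor $2$. Then, using $\KK\times\KK$ on all patches gives an admissible mesh. Any symmetric partition becomes regular if one also bisects the neighbors of equal length of all bisected intervals, which at most triples its size.

{\rm(c)} In general, strips may end at any cell, and their direction and distribution may vary from cell to cell. There is no bound on aspect ratios.
\end{remark}

\subsection{Local spaces and error indicators}
A \emph{line} $t$ of level $j$ is a grid line of $\GG_j$ that runs across one patch. Patch sides are included and counted once. The two rows of squares along $t$ are parametrized by $(x,y)\in t\times[-h_j,h_j]$, also if they lie in different patches. Let $W_j$ be the space of functions on $[-h_j,h_j]$ with mean zero which lie in $\PP_p$ on each of the four subintervals of length $h_{j+1}$. For a vertex $z$ of $\GG_j$, let $\omega_z$ be the union of the squares of $\GG_j$ that contain $z$, and let $\tom_z$ be the union of those that touch $\omega_z$. We define
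\begin{align*}
U_{(j,S)}&:=\PP_p(S)\otimes W_j\quad\text{for dyadic intervals }S\subseteq t\text{ with }|S|\ge h_j,\\
U_{(j,z)}&:=\{\xi\in\XX(\GG_{j+1}):\xi=0\text{ outside }\tom_z\text{ and }(\xi,1)=0\},
\end{align*}
where all functions are extended by zero. Let $\Lambda$ be the set of these indices. An index $\lambda=(j,\cdot)$ has level $j$, and $h_\lambda:=h_j$. Each $U_\lambda$ consists of piecewise polynomials on a bounded number of rectangles, however long $S$ is. With the $L^2$-projection $P_\lambda$ onto $U_\lambda$, the indicators of a residual $r$ are
\begin{equation}
\eta(\lambda,r):=h_\lambda^{-1/2}\|P_\lambda r\|.
\end{equation}

\subsection{An additive error functional}
Let $\Lambda_0\subset\Lambda$ consist of all $(j,z)$ and all $(j,E)$, where $E$ is an edge of $\GG_j$. The maps in the next proposition are constructed explicitly in Section~\ref{sec:splitting}.

\begin{proposition}\label{prop:split}
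There are linear maps $\psi\mapsto\psi_0\in\XX(\TT_0)$ and $\psi\mapsto\psi_\lambda\in U_\lambda$, $\lambda\in\Lambda_0$, on $H^{-1/2}$ with the following properties:
\begin{enumerate}[\rm(i)]
\item $\psi=\psi_0+\sum_{\lambda\in\Lambda_0}\psi_\lambda$ and $\sum_{\lambda\in\Lambda_0}h_\lambda\|\psi_\lambda\|^2\lesssim\|\psi\|_{-1/2}^2$.
\item $\|\sum_{\lambda\in\Lambda_0}\xi_\lambda\|_{-1/2}^2\lesssim\sum_{\lambda\in\Lambda_0}h_\lambda\|\xi_\lambda\|^2$ for arbitrary $\xi_\lambda\in U_\lambda$.
\item For $\psi\in L^2$, it holds that $\psi_{(j,z)}=0$ if, on each square of $\omega_z$, $\psi$ is a polynomial of degree at most $p$ in at least one of the two variables.
\item For $\psi\in L^2$, it holds that $\psi_{(j,E)}=(\mathsf B^*\otimes\mathsf D^*)\psi$ on $E\times[-h_j,h_j]$. Here, $\mathsf B^*$ is a projection of $L^2(E)$ onto $\PP_p$. The map $\mathsf D^*:L^2(-h_j,h_j)\to W_j$ is independent of $E$ and annihilates all functions which lie in $\PP_p$ on both halves of $[-h_j,h_j]$.
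\end{enumerate}
\end{proposition}

Let $\TT$ be striped and let $t$ be a line of level $j$, with its two sides labeled $\pm$. Let $\II_t^\pm(\TT)$ be the set of all $S\subseteq t$ which are an edge of a quartered square of level $j$, or a lateral side of a bisected rectangle of thickness $h_j$, where the square or rectangle lies on the side $\pm$ of $t$. The intervals within each family do not overlap. We set
\[
\UU_t^\pm(\TT):=\bigoplus_{S\in\II_t^\pm(\TT)}U_{(j,S)},\qquad \psi_t:=\sum_{E\subseteq t}\psi_{(j,E)} .
\]
Let $m_z(\TT)$ be the number of squares of level $j$ in $\tom_z$ which are not quartered. With $t$ and $z$ running through the lines and vertices of level $j$, we define
\begin{equation}\label{eq:functional}
\EE(\TT,\psi)^2:=\sum_{j\ge0}h_j\Big(\sum_t\sum_\pm\dist_{L^2}\big(\psi_t,\UU_t^\pm(\TT)\big)^2+\sum_zm_z(\TT)\,\|\psi_{(j,z)}\|^2\Big).
\end{equation}
This functional is additive. Indeed, by the Pythagorean theorem, $\EE(\TT_0,\psi)^2-\EE(\TT,\psi)^2$ is the sum of the \emph{gains}
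\begin{equation}\label{eq:gains}
h_j\sum_{E\subset\partial Q}\|\psi_{(j,E)}\|^2+h_j\sum_{z:\,Q\subseteq\tom_z}\|\psi_{(j,z)}\|^2
\qquad\text{and}\qquad
h_j\sum_{S\text{ lateral side of }R}\|P_{(j,S)}\psi_t\|^2
\end{equation}
of all quartered squares $Q$ and all bisected rectangles $R$, where $h_j$ is the side of $Q$ or the thickness of $R$, and $t\supseteq S$. A gain does not depend on the rest of the mesh.

\subsection{Adaptive algorithm}
Each step first adds local spaces to the current space, without overlaying any meshes. It then replaces the result by a single mesh.

\begin{algorithm}\label{alg}
\textbf{Input:} Parameter $K\ge1$. Set $\eps_\ell:=2^{-\ell}\|f\|_{1/2}$.\\
\textbf{Loop:} For $\ell=1,2,\dots$, do the following:
\begin{enumerate}[\rm(i)]
\item Set $\YY:=\XX(\TT_{\ell-1})$. For $k=1,2,\dots$, repeat {\rm(a)--(c)}:
\begin{enumerate}[\rm(a)]
\item Compute the Galerkin approximation $\tPhi\in\YY$ and set $r:=f-\V\tPhi$.
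\item If $\|r\|_{1/2}\le\eps_\ell$, set $k_\ell:=k$ and go to {\rm(ii)}.
\item Among the $\lambda\in\Lambda$ of level at most $k$ with $\eta(\lambda,r)\ge\eps_\ell/k$, if there are any, mark one with the largest indicator and replace $\YY$ by $\YY+U_\lambda$.
\end{enumerate}
\item For $n=1,2,4,\dots$, minimize
\begin{equation}\label{eq:objective}
\eps_\ell^{-2}\,\EE(\TT,\tPhi)^2+n^{-1}\,\#\TT\quad\text{over }\TT\in\T_{\rm gr},
\end{equation}
until the minimum is at most $K$. Let $\TT_\ell$ be the last minimizer.
\end{enumerate}
\textbf{Output:} Meshes $\TT_\ell$ and Galerkin approximations $\Phi_\ell\in\XX(\TT_\ell)$.
\end{algorithm}

\subsection{Optimal convergence}
Our benchmark is the size of the smallest admissible mesh which attains a given accuracy,
\[
N(\eps):=\min\{\#\TT:\TT\in\T,\ \dist_{H^{-1/2}}(\phi,\XX(\TT))\le\eps\}<\infty .
\]
We measure the algorithm by $n_\ell:=\max_{1\le i\le\ell}(\#\TT_i+k_i)$. Every space used up to step $\ell$, including the intermediate spaces $\YY$, has dimension $\lesssim n_\ell$.

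\begin{theorem}\label{thm:main}
There exists $K_0\ge1$ such that, for each $K\ge K_0$, there are constants $C,c>0$ for which Algorithm~\ref{alg} satisfies the following statements {\rm(i)--(iv)} for all $f$ and all $\ell\ge1$:
\begin{enumerate}[\rm(i)]
\item The error decays linearly on meshes of quasi-minimal size, i.e.,
\begin{equation}\label{eq:main}
\|\phi-\Phi_\ell\|_{-1/2}\le C\eps_\ell\qquad\text{and}\qquad\#\TT_\ell\le2K\,N(\eps_\ell).
\end{equation}
\item The intermediate spaces have quasi-minimal size as well, i.e., $n_\ell\le C\,N(c\,\eps_\ell)$.
\item The algorithm is instance optimal, i.e.,
\begin{equation}\label{eq:instance}
\|\phi-\Phi_\ell\|_{-1/2}\le C\min_{\Psi\in\XX(\TT)}\|\phi-\Psi\|_{-1/2}\quad\text{for all }\TT\in\T\text{ with }\#\TT<n_\ell/C.
\end{equation}
\item Step $\ell$ can be carried out with a number of operations that is polynomial in $n_\ell$. Here, an entry of a Galerkin system, an indicator, and a global or local (semi)norm of the residual each count as one operation.
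\end{enumerate}
The constants $K_0$ and $c$ depend only on $\Gamma$, its parametrization, $\V$, and $p$, while $C$ depends additionally on $K$.
\end{theorem}

In particular, if some sequence of admissible meshes yields $N(\eps)=\mathcal O(\eps^{-1/s})$, then $\|\phi-\Phi_\ell\|_{-1/2}=\mathcal O(n_\ell^{-s})$. Splines of degree $p$ and any smoothness on $\TT$ belong to $\XX(\TT)$ when they are pulled back as densities. Hence, they are included in the comparison~\eqref{eq:instance}.

In the stronger norm of $L^2$, no restriction on the meshes is needed. Suppose that $\V:L^2\to H^1$ is an isomorphism, as is the case for the Laplace and the Lam\'e operator \cite{verchota,dkv}, and let $f\in H^1$. The \emph{least-squares variant} of Algorithm~\ref{alg} is defined by three changes:
\begin{itemize}
\item Discrete solutions minimize $\|f-\V\Psi\|_1$, and $\|\cdot\|_1$ replaces $\|\cdot\|_{1/2}$ in $\eps_\ell$ and in (b).
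\item The indices are the dyadic rectangles $R$, of level $j$ if the shorter side is $h_j$. We use $U_R:=\PP_p\otimes\PP_p$ on $R$ and the indicators $\|P_Rg\|$, where $g\in L^2$ is given by $(g,\chi)=(r,\V\chi)_{H^1}$ for all $\chi\in L^2$.
\item In \eqref{eq:objective}, we use $\EE(\TT,\psi):=\dist_{L^2}(\psi,\XX(\TT))$ and minimize over $\T_{\rm all}$.
\end{itemize}
Define $N_{\rm all}(\eps)$ like $N(\eps)$, with $\T_{\rm all}$ and $L^2$ in place of $\T$ and $H^{-1/2}$.

\begin{theorem}\label{thm:L2}
There exists $K_0\ge1$ such that, for each $K\ge K_0$, the least-squares variant satisfies
\[
\|\phi-\Phi_\ell\|\le C\eps_\ell,\qquad\#\TT_\ell\le2K\,N_{\rm all}(\eps_\ell),\qquad n_\ell\le C\,N\log(N+1)\log^2(p+2)
\]
with $N:=N_{\rm all}(c\,\eps_\ell)$. In particular, $\|\phi-\Phi_\ell\|\le C\,\dist_{L^2}(\phi,\XX(\TT))$ for every dyadic mesh with $\#\TT<\#\TT_\ell/(2K)$. The work for step $\ell$ is polynomial in $n_\ell$ and $p$. The constants $K_0,C,c$ are independent of $f$ and of $p$.
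\end{theorem}

\begin{remark}
{\rm(a)} If $\V$ is elliptic but not symmetric, Theorem~\ref{thm:main} applies to the normal equation with the form $(\V\psi,\V\chi)_{H^{1/2}}$. By the C\'ea lemma, \eqref{eq:main}--\eqref{eq:instance} then also hold for the Galerkin approximations of \eqref{eq:model} on the resulting meshes.

{\rm(b)} The results have the following limits. The output consists of discontinuous piecewise polynomials, and the meshes $\TT_\ell$ need not satisfy {\rm(G2)}. As in \cite{gp2}, integrals are assumed to be exact, and one parameter has to pass a problem-dependent threshold. We do not claim linear cost. We leave open whether an algorithm of polynomial cost can achieve \eqref{eq:instance} with $\T_{\rm all}$ in place of $\T$.
\end{remark}

\section{Edge singularities and the need for remeshing}\label{sec:examples}

\subsection{Solutions with edge singularities}
In this subsection, constants may depend on $\phi$. Let $d(s):=\min\{s,1-s\}$. We suppose that there are $0<\beta<1$ and $A\ge1$ such that, on each parameter square,
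\begin{equation}\label{eq:regularity}
\|d(x_i)^{k-\beta}\,\partial_i^k\phi\|\le A^{k+1}k!\quad\text{for }i=1,2\text{ and all }k\in\N_0 .
\end{equation}
This permits singularities at all sides and corners. Neither algorithm uses any knowledge of them.

\begin{corollary}\label{cor:rates}
Under \eqref{eq:regularity}, Algorithm~\ref{alg} with $K\ge K_0$ satisfies
\[
\|\phi-\Phi_\ell\|_{-1/2}\lesssim n_\ell^{-(2p+3)/4}\le(\#\TT_\ell)^{-(2p+3)/4}.
\]
If the least-squares variant is run with degree $p\ge1$ up to step $\ell=p$, then
\[
\|\phi-\Phi_p\|_{-1/2}+\|\phi-\Phi_p\|\le C\exp\big(-b\,(\dim\XX(\TT_p))^{1/4}\big)
\]
with constants $b,C>0$ that are independent of $p$.
\end{corollary}

\begin{proof}
On a tensor mesh, the $L^2$-projection $\Pi=\Pi_1\Pi_2$ satisfies $\|\phi-\Pi\phi\|\le\sum_i\|\phi-\Pi_i\phi\|$. Thus, univariate estimates suffice. On an interval $I$ that contains $0$ or $1$, the error is at most $|I|^\beta\|d^{-\beta}\phi\|$. On any other interval, Taylor's formula bounds it by $|I|^{p+1}/(p+1)!$ times the local norm of $\partial_i^{p+1}\phi$.

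Let $0<H\le1/2$ and $\tau:=\beta/(p+1)$. Starting from $[0,1]$, bisect $I$ as long as $|I|>H\max_Id^{1-\tau}$. The final intervals satisfy $|I|\ge Hd^{1-\tau}/2$ on $I$, so that their number is at most $2H^{-1}\int_0^1d^{\tau-1}\lesssim H^{-1}$. The two outer intervals have length at most $H^{1/\tau}$, and $\max_Id\le2\min_Id$ on the others. Hence, $\|\phi-\Pi\phi\|\lesssim H^{p+1}$. Remark~\ref{rem:class}(b) gives an admissible refinement with $\mathcal O(H^{-2})$ elements. The Poincar\'e inequality and interpolation show that $\|v-\Pi v\|\lesssim H^{1/2}\|v\|_{1/2}$. By duality, $\|\phi-\Pi\phi\|_{-1/2}\lesssim H^{p+3/2}$. Therefore, $N(\eps)\lesssim\eps^{-4/(2p+3)}$ for $\eps\le\eps_0$, and Theorem~\ref{thm:main} gives the first claim.

For the second, take the points $2^{-i}$ and $1-2^{-i}$ for $1\le i\le L$, and divide each interval except the outer two into $2^s$ equal parts. The univariate error is at most $2^{-L\beta}A+2^{-s(p+1)}A^{p+2}$. With a sufficiently large fixed $s$ and $L$ proportional to $p$, we get $N_{\rm all}(c\,\eps_p)=\mathcal O(p^2)$. Theorem~\ref{thm:L2} yields the error $\mathcal O(2^{-p})$ with $\dim\XX(\TT_p)=\mathcal O(p^4)$.
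\end{proof}

Weighted analytic estimates of this kind are classical; see \cite{cdn} for elliptic systems. We verify \eqref{eq:regularity} in a case that includes the cube with $f=1$ from \cite[Section~4.1]{gp2}. Every Lipschitz polyhedron has patches of the required type: triangulate its surface and cut each triangle into three quadrilaterals.

\begin{lemma}
Let $\Omega$ be a polyhedron whose patches are planar convex quadrilaterals with bilinear $\gamma_m$. Let $\V$ be the Laplace single-layer operator, and let $f$ be the trace of a function that is harmonic near $\Gamma$. Then, \eqref{eq:regularity} holds.
\end{lemma}

\begin{proof}
The surface element is affine on each patch, so that it suffices to treat the physical density. Let $w$ be the single-layer potential of $\phi\in L^2$ minus the harmonic extension of $f$. Near $\Gamma$, it is harmonic on both sides and vanishes on $\Gamma$, and $\phi$ is the jump of its normal derivative.

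Let $x=\gamma_m(x_1,x_2)$ with, say, $d_1:=d(x_1)\le d_2:=d(x_2)$. The distances from $x$ to the patch sides and to the patch corners are $\simeq d_1$ and $\simeq d_2$, respectively. Let $e$ be the direction of the side at parameter distance $d_1$. Boundary H\"older continuity gives $|w|\lesssim d_2^\sigma$ at distance $\lesssim d_2$ from $x$, for some $\sigma>0$.

If $d_1/d_2$ is small, then $\Gamma$ divides a ball of radius $\simeq d_2$ around the nearest point of this side into two wedges of opening less than $2\pi$. By difference quotients, $\partial_e^lw$ is locally in $H^1$, harmonic in the wedges, and zero on their faces. The Caccioppoli inequality on $l$ nested balls and local boundedness bound it by $C^{l+1}l!\,d_2^{\sigma-l}$ on half the ball. In a wedge of opening $\vartheta$, such functions decay towards the edge with every exponent $\alpha<\min\{1,\pi/\vartheta\}$. Hence, for some $\alpha>1/2$,
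\[
|\partial_e^lw|\le C^{l+1}\,l!\,d_2^{\sigma-l}(d_1/d_2)^\alpha\quad\text{on a ball of radius}\simeq d_1\text{ around }x.
\]
If $d_1\simeq d_2$, the same bound follows from odd reflection across the face and the Cauchy estimates for harmonic functions. The latter argument, applied to $\partial_e^lw$, gives
\[
|\nabla_\Gamma^k\partial_e^l\phi(x)|\le C^{k+l+1}\,k!\,l!\,d_1^{-k}d_2^{-l}\,F(x)\quad\text{with }F:=d_1^{\alpha-1}d_2^{\sigma-\alpha}.
\]
Both parameter lines through $x$ are straight with constant velocity, and the velocity in $x_2$ is a multiple of $e$ up to $\mathcal O(d_1)$. Thus, $|d_i^k\partial_i^k(\phi\circ\gamma_m)|\le C^{k+1}k!\,F$ for $i=1,2$. Finally, $d_1^{-\beta}F\in L^2$ if $\beta<\min\{\alpha-1/2,\sigma\}$.
\end{proof}

\subsection{Nested meshes cannot be optimal}
By \eqref{eq:main}, for every $\eps>0$ some mesh of Algorithm~\ref{alg} has error $\mathcal O(\eps)$ and $\mathcal O(N(\eps))$ elements, with constants independent of $f$. No algorithm that only refines has this property, even if it knows $\phi$.

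\begin{proposition}\label{prop:nested}
For every $C\ge1$, there exist $\phi\in L^\infty$ and $\eps'>\eps''>0$ such that no pair of nested meshes $\TT',\TT''\in\T_{\rm all}$ satisfies
\begin{align*}
\dist_{H^{-1/2}}(\phi,\XX(\TT'))&\le C\eps',&\#\TT'&\le C\,N(\eps'),\\
\dist_{H^{-1/2}}(\phi,\XX(\TT''))&\le C\eps'',&\#\TT''&\le C\,N(\eps'').
\end{align*}
\end{proposition}

\begin{proof}
If such a pair exists, we may assume that $\TT''$ refines $\TT'$; otherwise, replace $\TT'$ by $\TT''$.

\noindent\textbf{Step 1:}
Let $\delta$ be a small power of $1/2$ and $n:=\delta^{-4}$. In one patch, let $Q_0:=[1/4,1/2]^2$. Let $B$ be the union of the $1/(4\delta)$ bands $[1/4,1/2]\times[(i+\frac12)\delta,(i+\frac12)\delta+\delta^2]$, $i\in\N$, in $Q_0$. Let $A$ be $Q_0$ without these bands and without the adjacent rows of height $\delta^2$. Let $\kappa\ne0$ be $1$-periodic, in $\PP_p$ on both halves of $[0,1]$, and orthogonal to $\PP_p$ on $[0,1]$. Set
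\[
\phi(x,y):=\sqrt n\,\big(\kappa(nx)1_A+\kappa(ny)1_B\big).
\]
Proposition~\ref{prop:split}(ii) shows that $\eps':=\|\phi-\sqrt n\,\kappa(nx)1_{Q_0}\|_{-1/2}\lesssim\delta^{1/2}$. Take the cells $\GG_2$, cut $Q_0$ into vertical strips of width $1/(2n)$, and grade its left and right neighbors geometrically. This mesh is admissible, so that $N(\eps')\lesssim n$.

Next, take all cells of side $\delta^2$. Use strips of width $1/(2n)$, vertical in $A$ and horizontal in $B$. Grade geometrically the cells to the left and right of $A$ and those above and below $B$. This admissible mesh represents $\phi$ exactly, so that $N(\eps)\lesssim n\delta^{-2}$ for all $\eps>0$. Only finitely many dyadic meshes have a given size. For sufficiently small $\eps''$, we thus have $\phi\in\XX(\TT'')$. Then, the skeleton of $\TT''$ contains $n\delta^2$ horizontal lines along each band.

\noindent\textbf{Step 2:}
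Call a dyadic square of side $1/n$ in $A$ \emph{missed} if its vertical midline shares no segment with the skeleton of $\TT'$. All elements which overlap a missed square have width at least $1/n$, so that each $\Psi\in\XX(\TT')$ is a polynomial in $x$ there. Fix $\theta,\zeta\in C_c^\infty(0,1)$ with $\theta\perp\PP_p$ and $\int\theta\kappa=\int\zeta=1$. Let $v$ be the sum of the rescaled copies of $\theta\otimes\zeta$ on the $m$ missed squares. Then, $\langle\phi-\Psi,v\rangle=mn^{-3/2}$ and $\|v\|_{1/2}^2\lesssim\|v\|\|v\|_1\lesssim m/n$. Hence, $\sqrt m/n\lesssim C\eps'$, i.e., $m\lesssim C^2\delta n^2$.

\noindent\textbf{Step 3:}
Cut the midlines of the $n/4$ columns of $Q_0$ at the heights $i\delta$. This gives $n/(16\delta)$ open segments. Each crosses one band and at least $n\delta/2$ squares of $A$. At most $2m/(n\delta)\lesssim C^2n$ segments meet only missed squares of $A$, and at most $4\#\TT'\lesssim Cn$ contain a vertex of $\TT'$. Every other segment lies entirely in the skeleton of $\TT'$, and hence in that of $\TT''$. For small $\delta$, this applies to at least half of the segments. By Step~1, each of them carries $n\delta^2$ vertices of $\TT''$. Thus, $\#\TT''\gtrsim n^2\delta=n\delta^{-3}$. For small $\delta$, this contradicts $\#\TT''\lesssim Cn\delta^{-2}$.
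\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:L2}}\label{sec:proof}
We first derive Theorem~\ref{thm:main}(i)--(iii) from four properties. We then prove Proposition~\ref{prop:split}, verify these properties, and bound the cost. Section~\ref{sec:L2} treats the least-squares variant.

\subsection{Abstract properties}\label{sec:abstract}
We will show the following with $B(n):=n$.
\begin{enumerate}
\item[\bf(P1)] \textbf{Local stability:} $\|\xi\|_{-1/2}\lesssim h_\lambda^{1/2}\|\xi\|$ for all $\lambda\in\Lambda$ and $\xi\in U_\lambda$.
\item[\bf(P2)] \textbf{Weak overlay estimate:} Let $\TT,\TT'\in\T_{\rm gr}$ and $n:=\#\TT+\#\TT'$. For all $\chi\in\XX(\TT)+\XX(\TT')$ and all $r\in H^{1/2}$ with $r\perp\XX(\TT_0)$,
\[
|\langle r,\chi\rangle|\lesssim B(n)^{1/2}\,\|\chi\|_{-1/2}\,\max\{\eta(\lambda,r):\lambda\in\Lambda\text{ has level at most }n\}.
\]
\item[\bf(P3)] \textbf{Reliability:} $\dist_{H^{-1/2}}(\psi,\XX(\TT))\lesssim\EE(\TT,\psi)$ for all $\TT\in\T_{\rm gr}$ and $\psi\in H^{-1/2}$.
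\item[\bf(P4)] \textbf{Efficiency:} $\EE(\TT^\sharp,\psi)\lesssim\dist_{H^{-1/2}}(\psi,\XX(\TT))$ for all $\TT\in\T$ and $\psi\in H^{-1/2}$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(i)--(iii)}]
The bounds \eqref{eq:main} are clear for $\ell=0$. Suppose that they hold for $\ell-1$, and abbreviate $\eps:=\eps_\ell$.

\noindent\textbf{Step 1:}
We bound $k_\ell$, with constants that may depend on $K$. Let $e:=\phi-\tPhi$. Throughout the inner loop, $\|e\|_a\le\|\phi-\Phi_{\ell-1}\|_a\lesssim\eps$. As long as the loop does not stop, \eqref{eq:residual} gives $\|e\|_a\ge c_1\eps$. Fix $0<c\le1$ such that $\|\psi\|_{-1/2}\le c\eps$ implies $\|\psi\|_a\le c_1\eps/2$. Choose $\TT_\star\in\T$ with $\#\TT_\star=N(c\eps)$ and $\Psi_\star\in\XX(\TT_\star)$ with $\|\phi-\Psi_\star\|_{-1/2}\le c\eps$. Then, $\chi:=\Psi_\star-\Phi_{\ell-1}$ satisfies $\|\chi\|_{-1/2}\lesssim\eps$. Since $\Phi_{\ell-1}\in\YY$, Galerkin orthogonality yields
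\[
\langle r,\chi\rangle=\|e\|_a^2-a(e,\phi-\Psi_\star)\ge\|e\|_a^2/2\ge c_1^2\eps^2/2 .
\]
Let $n:=\#\TT_\star+\#\TT_{\ell-1}\le(1+2K)N(c\eps)$. By (P2), some index of level at most $n$ has an indicator of size at least $c_2\eps B(n)^{-1/2}$. For $k\ge\max\{n,B(n)^{1/2}/c_2\}$, this index is eligible in (c), so that the marked index $\lambda$ satisfies the same lower bound. With $\xi:=P_\lambda r$ and (P1), adding $U_\lambda$ reduces $\|e\|_a^2$ at least by
\[
\langle r,\xi\rangle^2/\|\xi\|_a^2\gtrsim\eta(\lambda,r)^2\gtrsim\eps^2/B(n).
\]
This can happen only $\mathcal O(B(n))$ times. Hence, $k_\ell\lesssim B(n)\lesssim B(N(c\eps))$.

\noindent\textbf{Step 2:}
At the end of the inner loop, $\|\phi-\tPhi\|_{-1/2}\lesssim\eps$ by \eqref{eq:residual}. Let now $\TT_\star\in\T$ attain $N(\eps)$. Then, (P4) gives $\EE(\TT_\star^\sharp,\tPhi)\le C_1\eps$, where $C_1$ is independent of $K$ and $\ell$. For $n\ge N(\eps)$, the minimum of \eqref{eq:objective} is thus at most $K_0:=C_1^2+16$. Therefore, (ii) of the algorithm stops with $n<2N(\eps)$. We obtain $\#\TT_\ell\le Kn\le2KN(\eps)$ and $\EE(\TT_\ell,\tPhi)\le K^{1/2}\eps$. By (P3) and the C\'ea lemma, $\|\phi-\Phi_\ell\|_{-1/2}\lesssim K^{1/2}\eps$. This constant does not involve the induction hypothesis, and \eqref{eq:main} follows.

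\noindent\textbf{Step 3:}
Since $N(\cdot)$ is non-increasing, Steps~1--2 prove statement (ii). If $\TT\in\T$ satisfies $\#\TT<n_\ell/C\le N(c\eps)$, then $\dist_{H^{-1/2}}(\phi,\XX(\TT))>c\eps$. Together with \eqref{eq:main}, this proves statement (iii) after enlarging $C$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:split}}\label{sec:splitting}
We decompose the test functions and take adjoints. Let $\osc_j(v)^2:=\sum_z\min_{c\in\R}\|v-c\|_{L^2(\tom_z)}^2$, where $z$ runs through the vertices of $\GG_j$. We use two standard estimates:
\begin{equation}\label{eq:KJ}
\sum_{j\ge0}h_j^{-1}\osc_j(v)^2\lesssim\|v\|_{1/2}^2
\qquad\text{and}\qquad
\Big\|\sum_{j\ge0}v_j\Big\|_{1/2}^2\lesssim\sum_{j\ge0}h_j^{-1}\|v_j\|^2,
\end{equation}
where the $v_j$ are continuous piecewise polynomials of fixed degree on $\GG_{j+1}$. The first follows from the Poincar\'e inequality on $\tom_z$ and the $K$-method of interpolation. The second follows from $\|v_j\|_1\lesssim h_j^{-1}\|v_j\|$ and the $J$-method; see \cite[Chapter~3]{bl}.

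\noindent\textbf{Step 1 (one dimension):}
A polynomial in $\PP_{p+2}$ on $[0,1]$ is determined by its two end values and its \emph{moments}, i.e., its integrals against $\PP_p$. Let $\varphi_0,\varphi_1\in\PP_{p+2}$ have zero moments and $\varphi_i(k)=\delta_{ik}$. Let $\mathsf Bw\in\PP_{p+2}$ have zero end values and the moments of $w$. Then, the $L^2$-adjoint $\mathsf B^*$ is a projection onto $\PP_p$.

On the integer grid, let $\mathsf Jw$ be the continuous piecewise $\PP_{p+2}$-function which has the moments of $w$ on each interval, and whose value at a node is the mean of $w$ over the two adjacent intervals. Define $\mathsf J'$ in the same way for the grid of width $1/2$. On $[0,1]$, let $\mathsf B'w$ arise from $\mathsf J'w$ by setting the nodal values at $0$ and $1$ to zero. It depends only on $w|_{[0,1]}$. Let $\varphi_0':=\varphi_0(2\,\cdot)$ on $[0,1/2]$, extended by zero. With the means $\bar w$, $w_0$, $w_0'$ of $w$ over $[0,1]$, $[-1,1]$, $[-1/2,1/2]$, set
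\[
\mathsf Dw:=\tfrac12(\mathsf B'-\mathsf B)(w-\bar w)+(w_0'-\bar w)\,\varphi_0'-(w_0-\bar w)\,\varphi_0\quad\text{on }[0,1].
\]
Define $\mathsf Dw$ on $[-1,0]$ by the mirrored formula. Then, $\mathsf Dw$ is continuous with value $w_0'-w_0$ at $0$, vanishes at $\pm1$, and has zero moments on both halves of $[-1,1]$. Moreover, $\mathsf D$ annihilates constants and sees only the moments of $w$ on the four quarters of $[-1,1]$. Hence, after scaling, $\mathsf D^*$ has the properties stated in (iv). Let $\mathsf D_i$ be the translate of $\mathsf D$ to the node $i$. Since $\mathsf J$ and $\mathsf J'$ reproduce $\bar w$, we have
\begin{equation}\label{eq:1D}
(\mathsf J'-\mathsf J)w=\mathsf D_0w+\mathsf D_1w\quad\text{on }[0,1].
\end{equation}

\noindent\textbf{Step 2 (edges):}
A continuous function which lies in $\PP_{p+2}\otimes\PP_{p+2}$ on each square of $\GG_j$ is determined by its vertex values, its moments on the edges, and its integrals against $\PP_p\otimes\PP_p$ on the squares. These can be prescribed freely. We define $J_jv$ as follows. On the squares, take the integrals of $v$. On an edge $E$, take the moments of $x\mapsto(2h_j)^{-1}\int_{-h_j}^{h_j}v(x,y)\,dy$. At a vertex $z$, take the mean of $v$ over $\omega_z$. The operator $J_j$ is local, $L^2$-stable, and reproduces constants. Thus, $\|v-J_jv\|\lesssim\osc_j(v)$, and \eqref{eq:KJ} shows that $v=J_0v+\sum_j(J_{j+1}-J_j)v$ in $H^{1/2}$.

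For an edge $E$ of $\GG_j$, set $\Delta_{(j,E)}v:=(\mathsf B\otimes\mathsf D)v$ on $E\times[-h_j,h_j]$, with scaled operators. Its extension by zero is continuous. Orientations do not matter, since $\mathsf B$ and $\mathsf D$ commute with reflection. Consider the continuous remainder
\[
\rho:=(J_{j+1}-J_j)v-\sum_E\Delta_{(j,E)}v .
\]
Let $Q\in\GG_j$, and let $\Pi^x$ be the $L^2$-projection onto $\PP_p$ in the horizontal variable of $Q$, acting on $Q$ and on its upper and lower neighbors. Comparing degrees of freedom, we see that $\Pi^xJ_jv=\mathsf J\Pi^xv$ on $Q$, where $\mathsf J$ acts in $y$. The same identity on level $j+1$, followed by $\Pi^x$, gives $\Pi^xJ_{j+1}v=\mathsf J'\Pi^xv$. For the two horizontal edges of $Q$, we have $\Pi^x\Delta_{(j,E)}v=\mathsf D_i\Pi^xv$ with $i=0,1$. For the vertical ones, we have $\Pi^x\Delta_{(j,E)}v=0$ on $Q$, because $\mathsf D$ produces zero moments. By \eqref{eq:1D} and symmetry,
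\begin{equation}\label{eq:remainder}
\Pi^x\rho=0=\Pi^y\rho\quad\text{on each }Q\in\GG_j .
\end{equation}

\noindent\textbf{Step 3 (vertices):}
Let $\ZZ$ be the space of continuous functions on $[0,1]$ with zero moments which lie in $\PP_{p+2}$ on both halves. By \eqref{eq:remainder}, $\rho|_Q\in\ZZ\otimes\ZZ$ after scaling. On $\ZZ$, define
\[
\mathsf S_0\zeta:=\tfrac12\big(\zeta+\zeta(0)\varphi_0-\zeta(1)\varphi_1\big),\qquad\mathsf S_1\zeta:=\zeta-\mathsf S_0\zeta .
\]
These maps are mirror images of each other. The function $\mathsf S_i\zeta\in\ZZ$ agrees with $\zeta$ at $i$ and vanishes at $1-i$. For a vertex $z$, set $\Delta_{(j,z)}v:=(\mathsf S_i\otimes\mathsf S_k)\rho$ on each square in which $z$ is the corner $(i,k)$, and zero outside $\omega_z$. On an edge at $z$, its trace depends only on the trace of $\rho$. On all other edges, it vanishes. Hence, $\Delta_{(j,z)}v$ is continuous, for any number of squares at $z$. It satisfies \eqref{eq:remainder}, and $\sum_z\Delta_{(j,z)}v=\rho$. It depends only on the projection of $v$ onto $\XX(\GG_{j+1})$ in $\tom_z$, and it vanishes if $v$ is constant there.

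\noindent\textbf{Step 4 (adjoints):}
For $\lambda\in\Lambda_0$, the operators $\Delta_\lambda$ are uniformly $L^2$-bounded and satisfy $\Delta_\lambda=\Delta_\lambda P_\lambda$. On each level, their supports have bounded overlap. Set $\psi_0:=J_0^*\psi\in\XX(\TT_0)$ and $\psi_\lambda:=\Delta_\lambda^*\psi\in U_\lambda$. Then, (iv) holds by definition, and (iii) follows from \eqref{eq:remainder} for $\Delta_{(j,z)}v$. Each $\xi_\lambda\in U_\lambda$ has mean zero and is supported in some $\tom_z$ of the same level. Thus,
\[
\sum_\lambda|(\xi_\lambda,v)|\lesssim\Big(\sum_\lambda h_\lambda\|\xi_\lambda\|^2\Big)^{1/2}\Big(\sum_jh_j^{-1}\osc_j(v)^2\Big)^{1/2},
\]
and \eqref{eq:KJ} proves (ii). For any finite set of indices, the second estimate in \eqref{eq:KJ} yields
\[
\sum_\lambda h_\lambda\|\psi_\lambda\|^2=\Big\langle\sum_\lambda h_\lambda\Delta_\lambda\psi_\lambda,\psi\Big\rangle\lesssim\Big(\sum_\lambda h_\lambda\|\psi_\lambda\|^2\Big)^{1/2}\|\psi\|_{-1/2}.
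\]
This is the estimate in (i). The identity in (i) is the adjoint of $v=J_0v+\sum_\lambda\Delta_\lambda v$.\qed

\subsection{Verification of (P1)--(P4)}
Property (P1) follows from Proposition~\ref{prop:split}(ii), since $U_{(j,S)}\subseteq\bigoplus_{E\subseteq S}U_{(j,E)}$. For (P2) and (P4), we use that discrete functions have short representations.

\begin{lemma}\label{lem:structure}
Let $\TT$ be striped and $\Psi\in\XX(\TT)$. Then, $\Psi_{(j,z)}=0$ unless some square of level $j$ in $\omega_z$ is quartered. Moreover, $\Psi_t\in\UU_t^+(\TT)+\UU_t^-(\TT)$ for all lines $t$.
\end{lemma}

\begin{proof}
A square that is not quartered lies in a cell, where $\Psi$ is a polynomial in the direction of the strips. Hence, Proposition~\ref{prop:split}(iii) gives the first claim.

Each of the two rows along a line $t$ of level $j$ is tiled by quartered squares of level $j$ and by its intersections $R$ with cells of side at least $h_j$. We apply Proposition~\ref{prop:split}(iv) to the restriction of $\Psi$ to each tile. A quartered square with edge $E\subseteq t$ contributes an element of $U_{(j,E)}$. If the strips of the cell are normal to $t$, or if $R$ lies within one element, then $\Psi|_R$ is a polynomial in $y$ and contributes zero. Otherwise, $R$ is a bisected rectangle with a lateral side $S\subseteq t$. Then, $\Psi|_R$ is a polynomial in $x$, which $\mathsf B^*$ preserves on each edge, and the contribution lies in $U_{(j,S)}$.
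\end{proof}

\subsubsection{Verification of (P2)}
Together, $\TT$ and $\TT'$ involve fewer than $n$ quarterings and bisections, all on levels below $n$. By Lemma~\ref{lem:structure}, only $\mathcal O(n)$ of the $\chi_{(j,z)}$ are non-zero. Moreover, $\chi_t$ is a sum of $n_t$ functions from spaces $U_{(j,S)}$, where $\sum_j\sum_tn_t\le4n$. If $n_t>0$, the endpoints of these $S$ cut $t$ into at most $3n_t$ intervals $I$. On each of them, the restriction $\chi_I$ of $\chi_t$ lies in $\PP_p(I)\otimes W_j$.

Split $I$ into its maximal dyadic subintervals $S$. They have length at least $h_j$, and there are at most two of each length. The $L^\infty$--$L^2$ inverse estimate for polynomials shows that the restrictions $\chi_S\in U_{(j,S)}$ satisfy
\begin{equation}\label{eq:nikolskii}
\|\chi_S\|\le(p+1)\,(|S|/|I|)^{1/2}\,\|\chi_I\|.
\end{equation}
Hence, $\sum_S\|\chi_S\|\lesssim\|\chi_I\|$. With the maximum $\eta_{\max}$ from (P2) and $\langle r,\chi_0\rangle=0$, we obtain
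\[
|\langle r,\chi\rangle|\lesssim\eta_{\max}\sum_jh_j^{1/2}\Big(\sum_t\sum_{I\subseteq t}\|\chi_I\|+\sum_z\|\chi_{(j,z)}\|\Big).
\]
This sum has $\mathcal O(n)$ non-zero terms. The Cauchy--Schwarz inequality and Proposition~\ref{prop:split}(i) conclude the proof.

\subsubsection{Verification of (P3)}
If $m_z(\TT)=0$, then $U_{(j,z)}\subseteq\XX(\TT)$. Let $t$ be a line of level $j$. We call a maximal interval $S$ of $\II_t^+\cup\II_t^-$ \emph{good} if it is covered by each of the two families. In this case, $U_{(j,S)}\subseteq\XX(\TT)$. We define
\[
\Psi:=\psi_0+\sum_j\Big(\sum_{z:\,m_z(\TT)=0}\psi_{(j,z)}+\sum_t\sum_{S\subseteq t\text{ good}}P_{(j,S)}\psi_t\Big)\in\XX(\TT).
\]
Let $e^\pm$ be $\psi_t$ minus its $L^2$-projection onto $\UU_t^\pm$. By Proposition~\ref{prop:split}(i)--(ii), it suffices to show that
\[
\Big\|\psi_t-\sum_{S\text{ good}}P_{(j,S)}\psi_t\Big\|^2\lesssim\|e^+\|^2+\|e^-\|^2 .
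\]
Over good intervals and outside the maximal intervals, the function on the left equals $e^+$ or $e^-$.

It remains to consider a maximal $S$ which is not good, say $S\in\II_t^+$. Any $S'\in\II_t^-$ that overlaps $S$ is a proper subinterval. If there is one, then $|S|\ge2h_j$, so that $S$ lies on a cell of side $|S|$. By (G1), all cells touching $S$ have side at least $|S|/2\ge h_j$. Thus, $S'$ is not an edge of a quartered square of level $j$. It is a lateral side, and $|S'|=|S|/2$. Since $S$ is not good, one half $S_0$ of $S$ therefore overlaps no interval of $\II_t^-$. Over $S_0$, we have $e^-=\psi_t$, i.e., $P_{(j,S)}\psi_t=e^--e^+$. The norm of a polynomial on $S$ is controlled by its norm on $S_0$. Hence, over $S$, the norm of $\psi_t=e^++P_{(j,S)}\psi_t$ is controlled by those of $e^+$ and $e^-$. Summing the squares over $S$ proves (P3).

\subsubsection{Verification of (P4)}
The map $\EE(\TT^\sharp,\cdot)$ is a seminorm, and $\EE(\TT^\sharp,\cdot)\lesssim\|\cdot\|_{-1/2}$ by Proposition~\ref{prop:split}(i). It thus suffices to prove that $\EE(\TT^\sharp,\Psi)=0$ for $\Psi\in\XX(\TT)$.

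\noindent\textbf{Step 1:}
Let $\Psi_{(j,z)}\ne0$. By Lemma~\ref{lem:structure}, some $Q\in\GG_j$ in $\omega_z$ is quartered in $\TT$. Let $Q''\in\GG_j$ lie in $\tom_z$. Some $Q'\in\GG_j$ touches both $Q$ and $Q''$. For $j\ge2$, the parents of $Q$ and $Q''$ touch, since both contain the unique vertex of $\GG_{j-1}$ in $Q'$. By \eqref{eq:closure}, the grandparent of $Q''$ is quartered. Hence, the cells of $\TT$ which overlap $Q''$ have level at least $j-1$, and this is trivial for $j\le1$. Therefore, $Q''$ is quartered in $\TT^\sharp$, i.e., $m_z(\TT^\sharp)=0$.

\noindent\textbf{Step 2:}
Let $t$ have level $j$ and, say, $S\in\II_t^+(\TT)$. The elements of $\TT$ along $S$ on the side $+$ have normal extent at most $h_j/2$ and length at most $|S|$. By (G1)--(G2), those on the side $-$ have normal extent at most $h_j$ and length at most $2|S|$. Thus, every $T\in\TT^\sharp$ along $S$ has normal extent less than $h_j$ and length less than $|S|$. If the length of $T$ is less than $h_j$, then the square of level $j$ which contains $T$ is quartered in $\TT^\sharp$. Otherwise, $T$ is a strip parallel to $t$, and it lies in a bisected rectangle of thickness $h_j$. In both cases, the corresponding interval on $t$ is contained in $S$. Hence, $S$ is a union of intervals of $\II_t^+(\TT^\sharp)$, and also of intervals of $\II_t^-(\TT^\sharp)$. With Lemma~\ref{lem:structure}, we conclude that $\Psi_t\in\UU_t^+(\TT^\sharp)\cap\UU_t^-(\TT^\sharp)$.

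\subsection{Proof of Theorem~\ref{thm:main}(iv)}\label{sec:cost}
There are $\mathcal O(n_\ell)$ linear systems of size $\mathcal O(n_\ell)$. It remains to treat the marking and the remeshing, each of which optimizes over exponentially many candidates.

\subsubsection{Marking}
Define the majorants $\mu(j,z):=C\,|r|_{H^{1/2}(\tom_z)}$ and
\[
\mu(j,S)^2:=\int_S\int_{-h_j}^{h_j}\int_{-h_j}^{h_j}\frac{|r(x,y)-r(x,y')|^2}{|y-y'|^2}\,dy\,dy'\,dx .
\]
The vanishing means in the definition of $U_\lambda$ give $\eta(\lambda,r)\le\mu(\lambda)$, for a suitable geometric constant $C$. For fixed $j$ and $|S|$, the sum of all $\mu(\lambda)^2$ is $\lesssim\|r\|_{1/2}^2\lesssim\eps_\ell^2$. Here, we use that $H^{1/2}$ on two adjacent parameter squares embeds into $L^2_xH^{1/2}_y$. Hence, only $\mathcal O(k^4)$ indices of level at most $k$ satisfy $\mu(\lambda)\ge\eps_\ell/k$.

To find them, we arrange $\Lambda$ in a forest. The parent of $(j,S)$ with $|S|<1$ is $(j,S')$, where $S'$ is the dyadic parent of $S$. The parent of a full line of level $j\ge1$ is a nearest parallel line of level $j-1$. The parent of $(j,z)$ with $j\ge1$ is $(j-1,z')$, where $z'$ is a vertex of a square of $\GG_{j-1}$ containing $z$. Each index has a bounded number of children. The domains of integration are nested, so that $\mu$ does not increase from parent to child. A top-down search which stops where $\mu<\eps_\ell/k$ thus finds all eligible indices with $\mathcal O(k^4)$ evaluations.

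\subsubsection{Remeshing}
\noindent\textbf{Step 1:}
The function $\tPhi$ is a sum of $\mathcal O(n_\ell)$ polynomials on dyadic rectangles of level $\mathcal O(n_\ell)$. By Remark~\ref{rem:class}(b), there is a regular partition $\KK$ with $\mathcal O(n_\ell^2)$ intervals whose tensor mesh $\TT_\otimes\in\T$ satisfies $\tPhi\in\XX(\TT_\otimes)$. By Lemma~\ref{lem:structure}, all $\tPhi_t$ and $\tPhi_{(j,z)}$ together consist of $\mathcal O(\#\TT_\otimes)$ polynomial pieces. Hence, $\EE(\TT_0,\tPhi)$ and each gain \eqref{eq:gains} can be computed at polynomial cost. By (P4), $\EE(\TT_\otimes^\sharp,\tPhi)=0$. In particular, the loop over $n$ stops at the latest when $n\ge\#\TT_\otimes^\sharp$.

\noindent\textbf{Step 2:}
We show that some minimizer of \eqref{eq:objective} quarters only squares which are quartered in $\TT_\otimes^\sharp$. Given $\TT\in\T_{\rm gr}$, quarter only the squares that are quartered in both meshes. This preserves \eqref{eq:closure}. On the remaining cells of $\TT$, keep the strips. Any other cell $Q$ is a cell of $\TT_\otimes^\sharp$, say with horizontal strips. Since $\EE(\TT_\otimes^\sharp,\tPhi)=0$, only horizontal lines $t$ contribute to the gains inside $Q$, and their $\tPhi_t$ are polynomials in $x$ across $Q$.

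Bisect a full-width row of thickness $h_j$ in $Q$ if and only if it contains a square of level $j$ that is quartered in $\TT$, or a rectangle of thickness $h_j$ that is bisected horizontally in $\TT$. The parent of such a row has the same property, so that this defines strips in $Q$. Their number is at most that of the elements of $\TT$ in $Q$. Bisecting a row gains the entire contribution of its two lateral sides. Hence, the total gain does not decrease, and \eqref{eq:objective} does not increase.

\noindent\textbf{Step 3:}
Only polynomially many possible cells $Q$ remain. For each, let $c(Q)$ be the minimum, over all choices of strips in $Q$, of $n^{-1}$ times their number minus $\eps_\ell^{-2}$ times the gains. For either direction, this is a pruning problem on the binary tree of rows, which is solved bottom-up. Only the polynomially many rows along lines with $\tPhi_t\ne0$ and their ancestors can be worth bisecting. Up to an additive constant, \eqref{eq:objective} now becomes
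\[
\sum_{Q\text{ quartered}}\Big(\sum_{Q'\text{ child of }Q}c(Q')-c(Q)-\eps_\ell^{-2}\,{\rm gain}(Q)\Big).
\]
This is a sum of fixed weights over a set which has to be closed under the implications \eqref{eq:closure}. By \cite{picard}, a closed set of minimal weight in a finite directed graph is found by one minimum-cut computation, and thus at polynomial cost.\qed

\subsection{Proof of Theorem~\ref{thm:L2}}\label{sec:L2}
In this subsection, all constants are independent of $p$. The least-squares solutions are the Galerkin approximations for $(\V\psi,\V\chi)_{H^1}$, which is an equivalent scalar product on $L^2$. The function $g$ represents the corresponding residual, and $\|g\|\simeq\|r\|_1\simeq\|\phi-\tPhi\|$. We repeat Section~\ref{sec:abstract} with $L^2$ in place of $H^{\pm1/2}$, with $g$ in place of $r$, with weights $h_\lambda=1$, and with $\T_{\rm all}$ in place of $\T$ and $\T_{\rm gr}$. The properties (P1), (P3), and (P4) are trivial. It remains to verify (P2) with $B(n)=n\log(n+1)\log^2(p+2)$ and to bound the cost.

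\noindent\textbf{Step 1:}
By the Cauchy--Schwarz inequality, we may consider a single patch. There, $\chi$ is a sum of at most $n$ polynomials on dyadic rectangles $R_i$. Call the $x$-coordinates of their corners \emph{breakpoints}. Let $\KK_0:=\{[0,1]\}$. Let $\KK_{m+1}$ arise from $\KK_m$ by splitting each interval with interior breakpoints at a median one. After $L\lesssim\log(n+1)$ rounds, no interior breakpoints are left. With the $L^2$-projection $\Pi_m$ in $x$ onto the piecewise $\PP_p$-functions on $\KK_m$, we have the orthogonal splitting
\[
\chi=\Pi_0\chi+\sum_{m<L}(\Pi_{m+1}-\Pi_m)\chi .
\]
Over $I\in\KK_m$, only those $R_i$ with a breakpoint inside $I$ contribute to $(\Pi_{m+1}-\Pi_m)\chi$. If there are $n_I$ of them, this function consists of at most $6n_I$ polynomials on non-overlapping rectangles, and $\sum_{I\in\KK_m}n_I\le2n$. Similarly, $\Pi_0\chi$ has at most $2n+1$ pieces. Altogether, $\chi$ is a sum of $\mathcal O(n\log(n+1))$ functions $q$, each in $\PP_p\otimes\PP_p$ on a rectangle and zero elsewhere, with $\sum_q\|q\|^2=\|\chi\|^2$.

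\noindent\textbf{Step 2:}
Split both sides of such a rectangle into their maximal dyadic subintervals, which have length at least $2^{-n}$. In one direction, use the Cauchy--Schwarz inequality for the $\mathcal O(\log(p+2))$ subintervals of relative length at least $(p+1)^{-2}$, and use \eqref{eq:nikolskii} for the others. The norms of the restrictions then sum to $\lesssim\log^{1/2}(p+2)\|q\|$. Doing this in both directions, we get $|(g,q)|\lesssim\log(p+2)\|q\|\max_R\|P_Rg\|$, where $R$ has level at most $n$. Summing over $q$ proves (P2).

\noindent\textbf{Step 3:}
For the marking, we use the majorant $\|g\|_{L^2(R)}\ge\|P_Rg\|$, which is monotone in $R$. For each of the $(k+1)^2$ shapes, only $\mathcal O(k^2)$ rectangles reach the threshold $\eps_\ell/k$, and a top-down search finds them.

For the remeshing, take $\KK$ as in Section~\ref{sec:cost}. Suppose that $I$ lies within one interval of $\KK$, so that $\tPhi$ is a polynomial in $x$ on $I\times J$. In any dyadic partition of $I\times J$, delete the vertical cuts and extend the horizontal ones across $I$. This does not increase the number of elements. It does not increase the error either: the projection of $\tPhi$ in $y$ alone is still a polynomial in $x$, and it is the best approximation from a space which contains the old one. The same holds with $x$ and $y$ interchanged. Hence, it suffices to consider the polynomially many rectangles whose sides belong to the bisection tree of $\KK$. Since \eqref{eq:objective} is a sum over the elements, the bottom-up recursion of \cite{donoho} computes a minimizer by comparing, for each rectangle, no cut with the two possible bisections.\qed

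\end{document}
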